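# The topology of spaces of harmonic two-spheres in compact symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two harmonic spheres in an irreducible symmetric space of compact type can be joined through harmonic spheres if and only if they are homotopic and have the same energy. This is the first case of a Lefschetz theorem for spaces of harmonic spheres, whose range is read from an affine Dynkin diagram and does not depend on the energy. For unitons we obtain a sharp result: the space of based harmonic spheres of degree $k$ in $U(N)$ has a $(2N-3)$-connected map to $BU(k)$. This gives an Atiyah–Jones theorem for unitons, whose range necessarily depends on $N$. We also find the least energy of a harmonic sphere with given uniton number.

## 1. Introduction

Let $\mathrm{Harm}(M)$ be the space of harmonic maps $S^2=\mathbb P^1\to M$, with the $C^\infty$ topology. Let $\mathrm{Harm}^*(M)$ be the subspace of maps sending $\infty$ to a base point. The energy of a harmonic sphere in $U(N)$, or *uniton*, is a fixed multiple of an integer $k\ge0$, its degree. Write $\mathcal U_k(N)$ for the based unitons of degree $k$.

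Anand introduced uniton bundles and their monads in order to study the topology of $\mathcal U_k(N)$ [An1, §1; An2, §1]. His model was the Atiyah–Jones conjecture for instantons [AJ, BHMM1]. The difficulty is that spaces of harmonic spheres are in general singular and reducible.

### Previous results

Connected components have been determined one target at a time.

* For $S^n$, $n\ge3$, they are classified by energy (Verdier [Ve], Loo [Lo], Kotani [Ko], Guest–Ohnita [GO]). Their fundamental groups were computed in [FGKO].
* For $\mathbb{CP}^n$ they are classified by energy and degree. Guest and Ohnita reduced this to $n=2$, which Crawford [Cr] settled.
* Ohnita [Oh] and Mukai [Mu] treated some further classical targets, including $\mathbb{HP}^n$.
* For $U(N)$, connectedness at fixed energy is Theorem 2.9 of Guest's survey [Gu]. The corresponding statement for complex Grassmannians is also formulated there.

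Anand [An2] mentions some low-dimensional computations for unitons. I know of no earlier classification of components for all symmetric spaces, and no determination of higher homotopy groups of $\mathcal U_k(N)$ for general $k$.

### New results

A map is *$q$-connected* if, at all base points, it is bijective on $\pi_j$ for $j<q$ and surjective on $\pi_q$. Dimensions of varieties are complex.

**Theorem A.** *Let $M$ be an irreducible symmetric space of compact type. Two harmonic maps $S^2\to M$ lie in the same path component of $\mathrm{Harm}(M)$ if and only if they are homotopic and have the same energy.*

*Suppose also that $M$ is simply connected and not Hermitian. Then the components are indexed by the integers $k\geq 0$, and the $k$-th contains the degree $k$ branched covers of one fixed harmonic sphere. Each component has cyclic fundamental group. This group is trivial unless $M$ is a sphere, $Sp(n)$ or $SU(n)/SO(n)$.*

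To a simply connected $M$ is attached an affine Dynkin diagram $I$, with a set $S$ of one or two marked nodes. Based harmonic spheres in $M$ are the based *horizontal* rational curves in the corresponding affine flag variety $X$ (§2). Each subset $S\subseteq J\subsetneq I$ defines a finite-dimensional flag manifold $X_J\subset X$. Let $\mathrm{Hor}^*(X_J)$ be its space of based horizontal rational curves.

**Theorem B (Lefschetz theorem).** *Let $d$ be the distance from $S$ to $I\setminus J$ in the diagram. Then the inclusion $\mathrm{Hor}^*(X_J)\to\mathrm{Harm}^*(M)$ is $(2d-1)$-connected.*

In each classical family, $J$ can be chosen so that every curve in $X_J$ is horizontal and $d\ge\frac12\operatorname{rank}M-1$. This gives an Atiyah–Jones theorem for all these spaces (Corollary 2). For unitons a finer argument doubles the range.

**Theorem C.** *Let $N\ge2$ and $k\ge1$.*

1. *There is a natural rank $k$ vector bundle on $\mathcal U_k(N)$ whose classifying map $\mathcal U_k(N)\to BU(k)$ is $(2N-3)$-connected. It is never $(2N-2)$-connected. In particular,*
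$$\pi_j\,\mathcal U_k(N)\cong\pi_{j-1}U(k)\qquad(1\le j\le 2N-4).$$
2. *The map $\mathcal U_k(N)\to\Omega^3_kSU(N)$ that sends a uniton to its extended solution is an isomorphism on $\pi_j$ for $j\le\min(2k,\,2N-4)$.*

For instantons the stable range tends to infinity with $k$ alone. For unitons it cannot.

**Theorem D.** *Let $G\subset SU(N)$ be compact, simple and simply connected. Let $p>N(N-1)$ be a prime not dividing the Dynkin index of the inclusion. Then for no $k$ is the map from the $k$-th component of $\mathrm{Harm}^*(G)$ to $\Omega^3_kG$ surjective on $H_{2p-2}(\,\cdot\,;\mathbb F_p)$.*

By Bertrand's postulate, the optimal range in Theorem C(2) for large $k$ lies between $2N-4$ and $4N^2$. I do not determine it.

Finally, Anand showed that uniton number $2$ forces $k\ge4$, and asked for a general gap theorem [An2, §1 and Corollary 8.4]. Dong [Do] proved that minimal uniton number $m$ forces $k\ge m^2$. The optimal bound is cubic.

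**Theorem E.** *A harmonic sphere in $U(N)$ with minimal uniton number $m$ has degree at least $m(m+1)(m+2)/6$. Equality occurs for every $m\le N-1$.*

### Method

Deforming harmonic maps by loop group actions and Morse–Bott flows is the idea of Guest and Ohnita [GO]. The obstacle is bubbling. We choose the flow so that bubbling occurs only when a curve meets a Birkhoff cell of large codimension. A Kleiman-type general position argument then moves whole families of curves off those cells. It takes place in the group, so the singularities of $\mathrm{Harm}(M)$ play no role. Theorem C also needs a general position estimate for two points of a curve at once (Lemma 5).

## 2. The loop group model

This section collects standard facts.

Let $M$ be simply connected. There is a compact, simply connected, simple group $G$ such that one of the following holds.

* $M=G$. Put $\sigma=\mathrm{id}$ and $\omega=1$.
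* $M=G/K$, where $K$ is the fixed group of an involution $\sigma$. Put $\omega=-1$.

Fix an embedding $G\subset SU(N)$. Define
$$\mathcal G=\{g\in G_{\mathbb C}(\mathbb C((\lambda))) : g(\omega\lambda)=\sigma g(\lambda)\},\qquad \mathcal P=\mathcal G\cap G_{\mathbb C}(\mathbb C[[\lambda]]),\qquad X=\mathcal G/\mathcal P .$$
Let $H=\mathbb C^N((\lambda))$ and $H_+=\mathbb C^N[[\lambda]]$. We identify $g\mathcal P$ with the lattice $gH_+$, so the base point of $X$ is $o=H_+$. If $M=G$, then $X\simeq\Omega G$ [PS].

Let $\mathrm{Gr}_n$ be the Grassmannian of linear subspaces $W$ with
$$\lambda^nH_+\subset W\subset\lambda^{-n}H_+,\qquad \dim W/\lambda^nH_+=nN .$$
The projective varieties $Y_n=X\cap\mathrm{Gr}_n$ exhaust $X$.

A holomorphic map $f:\mathbb P^1\to Y_n$ is *horizontal* if $\lambda\,\partial/\partial z$ preserves the local sections of the family of subspaces $f(z)$. This is a closed condition. It is preserved by $\mathcal G$ and by rescaling $\lambda$. We call $f$ *based* if $f(\infty)=o$.

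**(F1) Extended solutions** [Uh, Se2, DPW, BG]. *For every $n\ge N-1$, the space $\mathrm{Harm}^*(M)$ is homeomorphic to the space of based horizontal holomorphic maps $f:\mathbb P^1\to Y_n$. The energy is a fixed positive multiple of the degree of $f$ in $\mathrm{Gr}_n$.*

For $M=G$ we have $f=\Phi H_+$, where $\Phi$ is the extended solution with $\Phi(\infty)=1$. For $M=G/K$ we have locally $f=FH_+$, where $F$ takes values in the unitary loops of $\mathcal G$. Any such $F$ is an extended frame:
$$F^{-1}dF=\lambda^{-1}\alpha'_{\mathfrak p}+\alpha_{\mathfrak k}+\lambda\alpha''_{\mathfrak p},$$
and the harmonic map is $F_{\lambda=1}K$. In this case $\Phi=F\,F_{\lambda=1}^{-1}$ is a globally defined extended solution.

The value $n=N-1$ suffices by Uhlenbeck's theorem: after left multiplication by a constant loop, $\Phi$ is a polynomial in $\lambda$ of degree at most $N-1$.

**(F2) Kac diagrams** [Kac, §§8.5–8.6]. *Up to completion, centre and derivation, $\operatorname{Lie}\mathcal G$ is an affine Kac–Moody algebra, with diagram $I$ say. Its simple root vectors have $\lambda$-degree $1$ on a subset $S\subset I$ and degree $0$ elsewhere.*

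*If $M$ is not Hermitian, $S$ is one node. If $M$ is Hermitian, with $\mathfrak p_{\mathbb C}=\mathfrak p_+\oplus\mathfrak p_-$, then $S$ consists of two nodes, with root vectors in $\lambda\mathfrak p_+$ and $\lambda\mathfrak p_-$ respectively. These nodes are adjacent only when $M$ is a complex projective space.*

Let $\mathcal B\subset\mathcal P$ and $\mathcal B^-$ be the standard opposite Borel subgroups. Let $\hat T$ be the maximal torus extended by the rescalings of $\lambda$. The simple roots are linearly independent characters of $\hat T$. Let $\mathfrak W$ be the Weyl group, and $\mathfrak W^S$ the set of shortest representatives of $\mathfrak W/\mathfrak W_{I\setminus S}$.

**(F3) Cells** ([Ku, Chapters 6–7]; see [PR] for twisted loop groups). *There are decompositions*
$$X=\bigsqcup_{v\in\mathfrak W^S}\mathcal Bvo=\bigsqcup_{v\in\mathfrak W^S}\mathcal B^-vo .$$
*The Schubert cell $\mathcal Bvo$ is an affine space of dimension $\ell(v)$ whose closure contains $o$. The weights of $\hat T$ on it are the roots $\beta>0$ with $v^{-1}\beta<0$. The intersection $\mathcal Buo\cap\mathcal B^-vo$ is empty or has codimension $\ell(v)$ in $\mathcal Buo$. Each $Y_n$ is a finite union of Schubert cells, and $\mathcal B$ acts on it through a connected algebraic group.*

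For $S\subseteq J\subsetneq I$, let $L_J\subset\mathcal G$ be the finite-dimensional connected semisimple group generated by the root subgroups of $J$. Put $X_J=L_Jo$. It is the union of the Schubert cells with $v\in\mathfrak W_J$.

## 3. General position

**Lemma 1.** *Let a connected complex algebraic group $B$ act continuously on a space $A$. Let $A^\circ\subset A$ be open, and let $e\ge1$. Suppose that for every $a\in A$ the set*
$$D_a=\{b\in B: ba\notin A^\circ\}$$
*lies in an algebraic subset of codimension at least $e$. Then $A^\circ\to A$ is $(2e-1)$-connected.*

*Proof.* Let $O\subset B$ be an open coordinate ball about $1$, and put
$$A'=\{(a,b)\in A\times O: ba\in A^\circ\}.$$
This set is open in $A\times O$, so the projection $A'\to A$ is a Serre microfibration. Its fibres $O\setminus D_a$ are $(2e-2)$-connected, by transversality. A Serre microfibration with $q$-connected fibres is $(q+1)$-connected ([GRW, Proposition 2.6], extending a lemma of Weiss). So $A'\to A$ is $(2e-1)$-connected.

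Let $u:(D^j,\partial D^j)\to(A,A^\circ)$ with $j\le2e-1$. Lift its boundary to $A'$ by $x\mapsto(u(x),1)$. This lift extends to a map $(u',b):D^j\to A'$ with $u'$ homotopic to $u$ relative to the boundary. Contracting $O$ to $1$ gives a homotopy, relative to the boundary, between $u'$ and $b\cdot u'$. The latter has image in $A^\circ$. ∎

## 4. Proof of Theorem B

Choose $n\ge N-1$ with $X_J\subset Y:=Y_n$.

**Step 1: an open set that retracts to $X_J$.** Choose a cocharacter $\tau:\mathbb C^*\to\hat T$ whose pairing with the simple roots is zero on $J$ and negative on $I\setminus J$. It commutes with $L_J$ and fixes $X_J$ pointwise. It contracts the negative root subgroups outside $L_J$ as $t\to0$, and the positive ones as $t\to\infty$. Hence
$$\lim_{t\to0}\tau(t)y\in L_Jvo\quad(y\in\mathcal B^-vo),\qquad \lim_{t\to\infty}\tau(t)y\in L_Jvo\quad(y\in\mathcal Bvo).\tag{1}$$

Write the Plücker vector of $y$ as $\sum y_j$, where $\tau(t)$ acts on $y_j$ by $t^j$. Normalize the weights so that $o$ has weight $0$. They are then independent of $n$.

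The connected set $L_Jvo$ consists of fixed points, so they all have the same weight $\mu(v)$. By (1), $\mu(v)$ is the lowest weight occurring in any point of $\mathcal B^-vo$. It is also the highest weight occurring in any point of $\mathcal Bvo$.

Since $o\in\overline{\mathcal Bvo}$, we get $\mu(v)\ge0$. Thus no negative weight occurs anywhere on $X$. If $\mu(v)=0$, it follows that $\tau$ fixes $\mathcal Bvo$ pointwise. Then every root $\beta>0$ with $v^{-1}\beta<0$ is supported on $J$, so $v\in\mathfrak W_J$. Conversely, $v\in\mathfrak W_J$ gives $vo\in X_J$ and $\mu(v)=0$. Therefore
$$U:=\{y\in Y:y_0\ne0\}=Y\cap\bigcup_{v\in\mathfrak W^S\cap\,\mathfrak W_J}\mathcal B^-vo .$$

The set $U$ is Zariski open in $Y$. The formula $\rho_t(y)=[\sum t^jy_j]$ defines a morphism $\mathbb C\times U\to U$. It fixes $X_J$, and $\rho_0(U)=X_J$.

Let $f$ be a based horizontal curve in $U$. Then $\rho_tf=\tau(t)f$ is based and horizontal for $t\ne0$. So is $\rho_0f$, because horizontality is closed. Hence the open set $A^\circ\subset\mathrm{Harm}^*(M)$ of curves contained in $U$ deformation retracts onto $\mathrm{Hor}^*(X_J)$.

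**Step 2: the complement of $U$.** Let $v\in\mathfrak W^S\setminus\mathfrak W_J$, and consider the set of nodes occurring in a reduced word for $v$. Every connected component of this set meets $S$. Otherwise the letters of that component could be commuted to the right end of the word, and $v$ would not be shortest in its coset.

The set also contains a node outside $J$. It therefore contains a path from $S$ to $I\setminus J$, and $\ell(v)\ge d+1$. By (F3), $Z=Y\setminus U$ meets every $\mathcal B$-orbit of $Y$ in codimension at least $d+1$.

**Step 3: moving curves off $Z$.** Let $B$ be the algebraic group through which $\mathcal B$ acts on $Y$. It fixes $o$ and preserves horizontality, so it acts on $\mathrm{Harm}^*(M)$.

The fibres of an orbit map all have the same dimension. So for every $y\in Y$ the set $\{b:by\in Z\}$ has codimension at least $d+1$ in $B$. For any curve $f$, the variety
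$$\{(b,z)\in B\times\mathbb P^1: bf(z)\in Z\}$$
therefore has dimension at most $\dim B-d$. Its projection to $B$ is the set of $b$ with $bf\notin A^\circ$. Lemma 1 with $e=d$ shows that $A^\circ\to\mathrm{Harm}^*(M)$ is $(2d-1)$-connected. With Step 1, this proves the theorem. ∎

## 5. Components and stable homology

Call $J$ *Hermitian* if every root of $L_J$ has $\lambda$-degree $-1$, $0$ or $1$. Then $X_J$ is a Hermitian symmetric space, and every holomorphic curve in it is horizontal. Indeed, a local lift $g$ to $L_J$ has $\lambda g^{-1}\partial_zg$ polynomial in $\lambda$. In this case $\mathrm{Hor}^*(X_J)$ is the space $\mathrm{Hol}^*(X_J)$ of all based rational curves.

### Proof of Theorem A

The homotopy class is constant along paths, and so is the energy, by (F1).

For the converse, homotopic maps have homotopic lifts to the universal cover, so we may assume that $M$ is simply connected. Evaluation at $\infty$ is a fibre bundle $\mathrm{Harm}(M)\to M$. Hence $\mathrm{Harm}^*(M)\to\mathrm{Harm}(M)$ is $1$-connected, and it suffices to treat based maps.

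*Suppose $M$ is not Hermitian.* Take $J=S$, so that $X_J=\mathbb P^1$ and $d=1$. By Theorem B, the map
$$\mathrm{Hol}^*(\mathbb P^1)\to\mathrm{Harm}^*(M)$$
is bijective on $\pi_0$ and surjective on $\pi_1$. It is composition with the nonconstant harmonic sphere $\varphi_1$ that corresponds to the identity of $\mathbb P^1$.

The components of the source are indexed by the degree $k\geq 0$. The corresponding energy is $k$ times that of $\varphi_1$. So energy classifies the components.

For $k\ge1$ we have $\pi_1\mathrm{Hol}_k^*(\mathbb P^1)=\mathbb Z$ [Se1], so the fundamental groups are cyclic. Suppose the marked node has a simple edge. That edge spans a Hermitian $J$ with $X_J=\mathbb P^2$, and the surjection on $\pi_1$ factors through $\pi_1\mathrm{Hol}_k^*(\mathbb P^2)$. This group is trivial, since $\mathrm{Hol}_k^*(\mathbb P^2)$ is the complement of a codimension $2$ subvariety of $\mathbb C^{3k}$.

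In Kac's tables, the marked nodes with no simple edge are the following.

* The short end nodes of $B_l^{(1)}$ and $D_{l+1}^{(2)}$, and the middle node of $C_2^{(1)}$. These give spheres.
* The extending nodes of $A_1^{(1)}$ and $C_l^{(1)}$. These give the groups $Sp(l)$.
* The long end nodes of $A_{2l}^{(2)}$ and $A_{2l-1}^{(2)}$, and the middle node of $D_3^{(2)}$. These give $SU(n)/SO(n)$.

*Suppose $M$ is Hermitian.* For $\mathbb{CP}^1$ the result is classical. For $\mathbb{CP}^n$, $n\ge2$, it is the theorem of [Cr, GO] quoted in §1. Otherwise the two marked nodes are not adjacent, and $X_S=\mathbb P^1\times\mathbb P^1$. By Theorem B the components of $\mathrm{Harm}^*(M)$ correspond to the bidegrees $(k_1,k_2)$ of curves $(f_1,f_2)$ in $X_S$.

An extended frame of such a curve is a product of commuting extended frames of $f_1$ and $f_2$. So $\alpha'_{\mathfrak p}$ is the sum of the corresponding forms for $f_1$ and $f_2$. By (F2), one summand lies in $\mathfrak p_-$ and the other in $\mathfrak p_+$. Thus the $\partial$- and $\bar\partial$-energies of the harmonic map are, in some order, $k_1\varepsilon_1$ and $k_2\varepsilon_2$, with constants $\varepsilon_i>0$.

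Their sum is the energy. Their difference is, up to sign, the integral of the Kähler form, which is a homotopy invariant. So energy and homotopy class determine $(k_1,k_2)$. ∎

### An Atiyah–Jones theorem for symmetric spaces

For $k\in\pi_2(X)=\mathbb Z^S$, a subscript $k$ denotes the maps of class $k$.

**Corollary 2.** *Let $J$ be Hermitian. Then $\mathrm{Hol}_k^*(X_J)\to\mathrm{Harm}_k^*(M)$ is $(2d-1)$-connected for every $k$. If all entries of $k$ are sufficiently large, then $\mathrm{Harm}_k^*(M)\to\Omega^2_kX$ is an isomorphism on integral homology in degrees at most $2d-2$.*

*Proof.* The first statement is Theorem B. By Step 2 of its proof, the Schubert cells outside $X_J$ have real dimension at least $2d+2$. So $\Omega^2X_J\to\Omega^2X$ is $(2d-1)$-connected. Finally, $\mathrm{Hol}_k^*(X_J)\to\Omega_k^2X_J$ is a homology isomorphism through a range that tends to infinity with the smallest entry of $k$ [BHMM2]. ∎

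The table gives Hermitian choices of $J$. In it, $l=\lfloor n/2\rfloor$, $p\le q$, and $Q^r$ is the $r$-dimensional quadric.

| $M$ | $X_J$ | $d$ |
|---|---|---|
| $SU(n)$ | $\mathrm{Gr}_l(\mathbb C^n)$ | $l$ |
| $Spin(n)$, $n\ge7$ | $SO(2l)/U(l)$ | $\lceil n/2\rceil-2$ |
| $Sp(n)$ | $Sp(n)/U(n)$ | $n$ |
| $G_2,\ F_4,\ E_6,\ E_7,\ E_8$ | $\mathbb P^2,\ Q^7,\ \mathrm{EIII},\ \mathrm{EVII},\ Q^{14}$ | $2,\ 4,\ 4,\ 6,\ 7$ |
| $SU(n)/SO(n)$, $n\ge3$ | $Sp(l)/U(l)$ | $\lceil n/2\rceil-1$ |
| $SU(2n)/Sp(n)$, $n\ge3$ | $SO(2n)/U(n)$ | $n-1$ |
| $\widetilde{\mathrm{Gr}}_p(\mathbb R^{p+q})$, $p\ge3$ | a complex Grassmannian | $\lceil p/2\rceil-1$ |
| $\mathrm{Gr}_p(\mathbb H^{p+q})$ | $\mathrm{Gr}_p(\mathbb C^{p+q})$ | $p$ |
| $\mathrm{Gr}_p(\mathbb C^{p+q})$, $p\ge2$ | a product of two spaces of the same type | $\lfloor p/2\rfloor$ |
| $Sp(n)/U(n)$, $n\ge2$ | a product of two spaces of the same type | $l$ |
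| $SO(2n)/U(n)$, $n\ge4$ | a product of two spaces of the same type | $l-1$ |

In the first six rows one deletes a suitable node at maximal distance from $S$. In the next two one deletes a node at each end of the diagram. In the last three one deletes a midpoint of each path joining the marked nodes.

## 6. Proof of Theorem C

A based harmonic sphere in $U(N)$ has determinant $1$, so we take $M=SU(N)$. Put $n=N-1$ and $\nu=N(N-1)$. Then $Y_n$ consists of the $W\in\mathrm{Gr}_n$ with $\lambda W\subset W$. By (F1),
$$\mathcal U:=\mathcal U_k(N)\ \subset\ \mathcal R:=\mathrm{Hol}_k^*(\mathrm{Gr}_n).$$
For $f\in\mathcal R$, the bundle $E_f=f/\lambda^nH_+$ on $\mathbb P^1$ has rank $\nu$ and degree $-k$. The bundle in Theorem C has fibres
$$V_f=H^1(\mathbb P^1,E_f(-1)).$$

Extend the standard basis of $\mathbb C^N$ by $e_{i+Nj}=\lambda^je_i$. Let $H_{\le j}$ be the space of finite linear combinations of the $e_i$ with $i\le j$. Let $H_{>j}$ be the closed span of the other $e_i$. Thus $H_+=H_{>0}$. For $W\in\mathrm{Gr}_n$,
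$$\dim(W\cap H_{\le j})-\operatorname{codim}(W+H_{\le j})=j.\tag{2}$$
Define
$$r(W)=\max\{r:W\cap H_{\le-r}\ne0\},\qquad s(W)=\max\{s:W+H_{\le s}\ne H\}.$$
Let $r(f)$ and $s(f)$ be the maxima of these numbers along the curve $f$. Both are nonnegative, because a nonconstant curve must leave the affine cell $\{W:W\oplus H_{\le0}=H\}$. Put
$$\mathcal R^\circ=\{f\in\mathcal R: r(f)+s(f)\le N-2\},\qquad\mathcal U^\circ=\mathcal U\cap\mathcal R^\circ .$$
These are open subsets of $\mathcal R$ and $\mathcal U$. We study the three maps
$$\mathcal U\longleftarrow\mathcal U^\circ\longrightarrow\mathcal R^\circ\longrightarrow BU(k).$$

**Lemma 3.** *The map $\mathcal R^\circ\to BU(k)$ classifying $V$ is $(2N-3)$-connected.*

*Proof.* We use Kalman's realization theorem [Haz, MH]. Write
$$\lambda^{-n}H_+/\lambda^nH_+=P\oplus Q,\qquad P=\langle e_1,\dots,e_\nu\rangle,\quad Q=\langle e_{1-\nu},\dots,e_0\rangle .$$
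Consider the vector space of triples of linear maps
$$\alpha:\mathbb C^k\to\mathbb C^k,\qquad a:\mathbb C^k\to Q,\qquad b:P\to\mathbb C^k .$$
A triple is *minimal* if $ax\ne0$ for every eigenvector $x$ of $\alpha$, and $yb\ne0$ for every left eigenvector $y$. The theorem says that the minimal triples form a principal $GL_k$-bundle over $\mathcal R$, by
$$f(z)=\{u+ax: u\in P,\ x\in\mathbb C^k,\ (z-\alpha)x=bu\}.$$

The map $(x,u)\mapsto(z-\alpha)x-bu$ presents $E_f$ as the kernel of a surjection $\mathcal O^k\oplus(P\otimes\mathcal O)\to\mathcal O(1)^k$. Twisting by $\mathcal O(-1)$ and taking cohomology identifies the associated rank $k$ bundle with $V$. So on $\mathcal R\times\mathbb P^1$ there is an exact sequence
$$0\to E\to V\oplus P\to V\otimes\mathcal O(1)\to0.\tag{3}$$

For $0\le r,s\le N-1$, the formula for $f$ gives the following.

* $r(f)\ge r$ if and only if some eigenvector $x$ has $ax\in H_{\le-r}$. For fixed $x$ this is $r$ linear conditions on $a$.
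* $s(f)\ge s$ if and only if some left eigenvector $y$ has $ybe_1=\dots=ybe_s=0$. For fixed $y$ this is $s$ linear conditions on $b$.

For the second statement, note that the projection of $f(z)$ to $P$ has annihilator $\{yb:y(z-\alpha)=0\}$.

Let $\Delta$ be the closed set of all triples that admit such $x$ and $y$ for some $r,s\ge0$ with $r+s=N-1$. Every nonminimal triple lies in $\Delta$: take $r=0$ or $s=0$. So the complement of $\Delta$ is exactly the principal bundle over $\mathcal R^\circ$.

The variety of all $(\alpha,[x],[y])$, with $x$ an eigenvector and $y$ a left eigenvector, has dimension $k^2$. Indeed, $GL_k$ has at most two orbits on pairs $([x],[y])$, and the allowed $\alpha$ form the Lie algebra of the stabilizer of the pair. Hence $\Delta$ has codimension at least $N-1$, and its complement is $(2N-4)$-connected. That complement is the homotopy fibre of $\mathcal R^\circ\to BU(k)$. ∎

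**Lemma 4.** *The inclusion $\mathcal U^\circ\to\mathcal R^\circ$ is a weak homotopy equivalence.*

*Proof.* For $p,q\ge1$ with $p+q\le N$, put
$$O_{p,q}=\{W\in\mathrm{Gr}_n: r(W)<p,\ s(W)<q\},\qquad \Gamma_{p,q}=\{W\in\mathrm{Gr}_n:H_{>q}\subset W\subset H_{>-p}\}.$$
Since $\lambda H_{>-p}\subset H_{>q}$, the Grassmannian $\Gamma_{p,q}$ lies in $Y_n$, and every holomorphic curve in it is horizontal.

Define $\tau(t)e_i=t^{-w(i)}e_i$, where
$$w(i)=\begin{cases}2j&\text{if } -p<i-Nj\le q,\\ 2j+1&\text{if } q<i-Nj\le N-p.\end{cases}$$
Since $w(i+N)=w(i)+2$, the map $\tau(t)$ is a constant diagonal matrix composed with a rescaling of $\lambda$. So it preserves $\mathcal U$.

The Plücker coordinates of lowest weight are those whose index set contains every $i>q$ and no $i\le-p$. One of them is nonzero at $W$ exactly when $W\cap H_{\le-p}=0$ and $W+H_{\le q}=H$, that is, when $W\in O_{p,q}$. As in §4, $\tau$ extends over $t=0$ and retracts $O_{p,q}$ holomorphically onto $\Gamma_{p,q}$.

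Let $\mathcal R_{p,q}\subset\mathcal R$ be the open set of curves contained in $O_{p,q}$. Both $\mathcal R_{p,q}$ and $\mathcal U\cap\mathcal R_{p,q}$ deformation retract onto $\mathrm{Hol}_k^*(\Gamma_{p,q})$. So the inclusion of the second in the first is a homotopy equivalence.

The sets $\mathcal R_{p,q}$ with $p+q=N$ cover $\mathcal R^\circ$. Their intersections are again sets $\mathcal R_{p,q}$, with $p+q\le N$. A map that is a weak equivalence over all finite intersections of an open cover is a weak equivalence [Hat, Corollary 4K.2]. ∎

The group $B=GL_N(\mathbb C[\lambda]/\lambda^{2n})$ acts on $\mathcal U$. The next lemma is the main estimate. Its difficulty is that the maxima $r(f)$ and $s(f)$ may be attained at different points of the curve.

**Lemma 5.** *For $f\in\mathcal U$, the set $\{g\in B:gf\notin\mathcal U^\circ\}$ has codimension at least $N-1$.*

*Proof.* This set is a finite union of constructible sets
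$$D_{r,s}=\{g: r(gf)=r,\ s(gf)=s\},\qquad r,s\ge0,\quad r+s\ge N-1 .$$
Fix $r,s$ and put $q=\lfloor(r+s)/N\rfloor$. We show that
$$\operatorname{codim}D_{r,s}\ge r+s-q.\tag{4}$$
This suffices, because $t-\lfloor t/N\rfloor$ is nondecreasing on the integers and equals $N-1$ at $t=N-1$.

For each $g\in D_{r,s}$ there are points $z_1,z_2$ such that the lattices $W_i=gf(z_i)$ satisfy $r(W_1)=r$, $s(W_2)=s$, and one of the following conditions:

* (i) $z_1=z_2$;
* (ii) $r(W_2)<r$.

Indeed, choose $z_2$ first, and take $z_1=z_2$ if $r(W_2)=r$.

Fix $(z_1,z_2)$ and one of the two cases. We claim that the corresponding $g\in D_{r,s}$ form a set of codimension at least $r+s+1-q$ in case (i), and at least $r+s+2-q$ in case (ii). The pair $(z_1,z_2)$ has one parameter in case (i) and two in case (ii), so the claim implies (4).

*Tangent conditions.* Let $\Sigma$ be a smooth locally closed subvariety of this set, and let $g\in\Sigma$. By (2) and the maximality of $r$ and $s$:

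* $W_1\cap H_{\le-r}$ is a line $\mathbb Cv$, and the annihilator $\Psi$ of $W_1+H_{\le-r}$ has dimension $r+1$;
* the annihilator of $W_2+H_{\le s}$ is a line $\mathbb C\phi$, and $\Upsilon=W_2\cap H_{\le s}$ has dimension $s+1$.

We write these covectors as rows of Laurent polynomials, using the pairing $\operatorname{Res}_{\lambda=0}\psi(\lambda)u(\lambda)\,d\lambda$.

These dimensions are constant along $\Sigma$, so the two intersections vary holomorphically. Let $\xi g$ be tangent to $\Sigma$, with $\xi$ represented in $\mathfrak{gl}_N[[\lambda]]$. Differentiating a local section of each intersection gives
$$\xi v\in W_1+H_{\le-r},\qquad \xi\Upsilon\subset W_2+H_{\le s}.$$
Equivalently, $\operatorname{Res}\operatorname{tr}(\xi A)\,d\lambda=0$ for every matrix $A$ in
$$\mathcal N=v\Psi+\Upsilon\phi\subset\mathfrak{gl}_N[\lambda,\lambda^{-1}].$$

The algebra $\lambda^{-1}\mathfrak{gl}_N[\lambda^{-1}]$ preserves every $H_{\le j}$, so it pairs to zero with $\mathcal N$. Hence a nonzero element of $\mathcal N$ pairs nontrivially with $\mathfrak{gl}_N[[\lambda]]$. It follows that
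$$\operatorname{codim}\Sigma\ge\dim\mathcal N=r+s+2-\dim(v\Psi\cap\Upsilon\phi).\tag{5}$$

*The overlap.* If $u\phi=v\psi$, then $u=hv$ for some $h\in\mathbb C(\lambda)$. So it suffices to bound the dimension of the space of rational functions $h$ with $hv\in\Upsilon$.

For a nonzero Laurent polynomial vector $x$, let $\operatorname{top}(x)$ be the largest $i$ such that $e_i$ occurs in $x$. Then $\operatorname{top}(v)=-r$. Multiplying by a Laurent polynomial with highest exponent $j$ adds $Nj$ to $\operatorname{top}$.

The vector $v$ has no zero $c\in\mathbb C^*$. Otherwise $v/(\lambda-c)$ would be a Laurent polynomial vector with top $-r-N$. It would lie in $W_1$, since $\lambda-c$ is a unit of $\mathbb C[[\lambda]]$. This contradicts $r(W_1)=r$.

So any nonzero $h$ with $hv\in\Upsilon$ is a Laurent polynomial. Let $j_-$ and $j_+$ be its lowest and highest exponents.

From $hv\in H_{\le s}$ we get $-r+Nj_+\le s$, so $j_+\le q$.

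Since $h$ is $\lambda^{j_-}$ times a unit of $\mathbb C[[\lambda]]$, we have $\lambda^{j_-}v\in W_2$. Hence $r(W_2)\ge r-Nj_-$. But $r(W_2)\le r(gf)=r$. So $j_-\ge0$, and $j_-\ge1$ in case (ii).

The overlap in (5) therefore has dimension at most $q+1$ in case (i), and at most $q$ in case (ii). This proves the claim. ∎

**Connectivity.** By Lemmas 1 and 5, $\mathcal U^\circ\to\mathcal U$ is $(2N-3)$-connected. By Lemmas 3 and 4, so is the composite $\mathcal U^\circ\to\mathcal U\to BU(k)$. Hence $\mathcal U\to BU(k)$ is $(2N-3)$-connected.

**The Atiyah–Jones map.** Let $\eta$ be the virtual bundle $[W/\lambda^jH_+]-[H_+/\lambda^jH_+]$ on $X\simeq\Omega SU(N)$, where $j$ is large. Its classifying map is the composite
$$\Omega SU(N)\to\Omega SU\simeq BU$$
of stabilization and Bott periodicity [PS, Chapters 6 and 8]. This is an isomorphism on $\pi_i$ for $i\le2N-2$.

By (3), the pullback of $\eta$ under evaluation $\mathcal U\times\mathbb P^1\to X$ is
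$$[E]-\nu=-[V]\cdot([\mathcal O(1)]-1).\tag{6}$$
The last factor is the Bott class. So the composite
$$\mathcal U\to\Omega^2X\to\Omega^2BU\simeq\mathbb Z\times BU$$
classifies $-[V]$.

Since $BU(k)\to BU$ is $(2k+1)$-connected, this composite is an isomorphism on $\pi_j$ for $1\le j\le\min(2k,2N-4)$. The second arrow is an isomorphism on $\pi_j$ for $j\le2N-4$. This proves part (2).

**Sharpness.** The class $\mathrm{ch}_N(\eta)$ is the cohomology suspension of a primitive class in $H^{2N+1}(SU;\mathbb Q)$. That class vanishes on $SU(N)$. So (6) gives $\mathrm{ch}_{N-1}(V)=0$ on $\mathcal U$. But $\mathrm{ch}_{N-1}\ne0$ in $H^{2N-2}(BU(k);\mathbb Q)$, and a $(2N-2)$-connected map is injective on $H^{2N-2}$. This completes the proof of Theorem C. ∎

The bound $2k$ in part (2) is also sharp when $2\le k\le N-3$. In that case $\pi_{2k+1}\mathcal U_k(N)=\pi_{2k}U(k)=\mathbb Z/k!$, whereas $\pi_{2k+4}SU(N)=0$.

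## 7. Proof of Theorem D

Restrict $\eta$ to $\Omega G$. Let $\theta\in H^{2p-2}(\Omega^3G;\mathbb F_p)$ be the double cohomology suspension of $c_p(\eta)$. That is, pull $c_p(\eta)$ back by evaluation and integrate over $S^2$.

On $\mathrm{Harm}^*(G)\times S^2$, the class $\eta$ is stably represented by the bundle $E$, of rank $N(N-1)<p$. So $\theta$ vanishes on $\mathrm{Harm}^*(G)$. It remains to show that $\theta$ is nonzero on every component of $\Omega^3G$. Suspension classes are primitive, so it is enough to consider the identity component.

Pull back along a generator $S^3\to G$ of $\pi_3G$. The ring $H^*(\Omega S^3;\mathbb Z)$ has basis $\gamma_j=x^j/j!$, with $x$ of degree $2$. The components of $\mathrm{ch}(\eta)$ are suspensions of classes on $S^3$. So $\mathrm{ch}(\eta)=\pm\iota x$, where $\iota$ is the Dynkin index. Hence $c_p(\eta)=\pm\iota^p\gamma_p$.

Let $T\to\Omega S^3$ be the circle bundle with Euler class $x$. It is the $2$-connected cover, so $\Omega^2T\simeq\Omega^3_0S^3$. Since $x\gamma_{j-1}=j\gamma_j$, the Gysin sequence gives $H^{2j}(T;\mathbb Z)=\mathbb Z/j$ for $j\geq 1$, generated by $\gamma_j$. The odd cohomology is zero.

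Thus $T$ is $(2p-2)$-connected after localization at $p$, and $\gamma_p\ne0$ in $H^{2p}(T;\mathbb F_p)$. For a $(c-1)$-connected space, cohomology suspension is injective in degrees at most $2c-1$. Applying this twice shows that $\gamma_p$ has nonzero double suspension. Since $p\nmid\iota$, we get $\theta\ne0$. ∎

## 8. Proof of Theorem E

Assume $m\ge1$. We use Uhlenbeck's normalization ([Uh, §13]; see also [GO, Theorem 1.2]). After left multiplication by a constant loop, the extended solution is a polynomial $\Phi=\sum_{j=0}^mT_j\lambda^j$ such that $T_m\not\equiv0$ and the images of the $T_0(z)$ span $\mathbb C^N$. The degree $m$ of a solution in this form is the minimal uniton number.

Put $W=\Phi H_+$. Then $\lambda^mH_+\subset W\subset H_+$, and $\lambda^{m-1}H_+\not\subset W(z)$ for generic $z$. The bundle $W/\lambda^mH_+$ has degree $-k$.

Filter its sheaf of sections by order of vanishing in $\lambda$. The graded pieces are the subsheaves
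$$A_i=(W\cap\lambda^{i-1}H_+)/(W\cap\lambda^iH_+)\subset\mathcal O^N,\qquad 1\le i\le m.$$
So $\sum\deg A_i=-k$. For $i<m$, the conditions $\lambda W\subset W$ and $\lambda\partial_zW\subset W$ give $A_i\subset A_{i+1}$ and $\partial_zA_i\subset A_{i+1}$. Moreover $A_1$ lies in no proper constant subspace, and $\operatorname{rank}A_m<N$.

Let $C\subsetneq\mathbb C^N$ be the space of constant vectors that are rational sections of $A_m$. Let $\bar A_i$ be the image of $A_i$ in $\mathcal O\otimes(\mathbb C^N/C)$. The kernel of $A_i\to\bar A_i$ is a subsheaf of a trivial bundle, so $\deg A_i\le\deg\bar A_i$. We make two observations.

*The rank of $\bar A_i$ is at least $i$.* First, $\bar A_1\ne0$. Suppose that $\bar A_i$ and $\bar A_{i+1}$ had equal rank for some $i<m$. Their common generic fibre would be stable under $\partial_z$, hence spanned by constant vectors. But $\bar A_m$ has no nonzero constant rational section.

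*Every line summand of $\bar A_i$ has degree at most $-(m+1-i)$.* A summand $\mathcal O(-j)$ is generated by a nonzero polynomial vector of degree at most $j$. If $j\le m-i$, its last nonzero derivative is a constant section of $\bar A_m$, which is impossible.

Every vector bundle on $\mathbb P^1$ is a sum of line bundles, so $\deg\bar A_i\le-i(m+1-i)$. Therefore
$$k\ge\sum_{i=1}^m i(m+1-i)=\frac{m(m+1)(m+2)}6 .$$

For equality, let $A_i\cong\mathcal O(-(m+1-i))^{\oplus i}$ be the rank $i$ osculating bundle of the rational normal curve in $\mathbb P^m$. Take
$$W=A_1+\lambda A_2+\dots+\lambda^{m-1}A_m+\lambda^mH_+ .$$
This curve is horizontal and in Uhlenbeck's form, with uniton number $m$ and the stated degree. For $N>m+1$, add a constant summand. ∎
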